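\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Red}{\operatorname{Red}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Rist}{\operatorname{Rist}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Aut}{\operatorname{Aut}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Reducible fibers of iterated rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a rational function of degree at least two over a finitely generated field $K$ of characteristic zero. We show that there is a number $N$, depending only on $A$, such that for each $n$ only finitely many $a\in K$ make $A^{\circ N}(x)-a$ irreducible and $A^{\circ n}(x)-a$ reducible over $K$. If $A$ is not a Latt\`es map and is not conjugate to $z^{\pm d}$ or $\pm T_d$, we prove a similar statement for the number of irreducible factors. We also treat the Davenport--Lewis--Schinzel problem for iterates: for all large $n$, the curve $A^{\circ n}(x)-h(y)=0$ is reducible exactly when $h$ factors through a member of a finite list of rational functions that depends only on $A$.
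\end{abstract}

\maketitle

\section{Introduction}

Let $A\in\C(z)$ have degree $d\geq 2$, and let $A^{\circ n}$ be its $n$th iterate. Latt\`es maps and conjugates of $z^{\pm d}$ and $\pm T_d$ will be called \emph{special}. The subject of this paper is the reducibility of the equations
\begin{equation}\label{fib}
A^{\circ n}(x)-a=0,\qquad a\in K,
\end{equation}
over a finitely generated field $K\subset\C$, and the reducibility of the curves
\begin{equation}\label{cur}
A^{\circ n}(x)-h(y)=0,
\end{equation}
where $h$ is a rational function or, more generally, a non-constant meromorphic function on a compact Riemann surface.

For $F\in K(z)$, let $\Red_K(F)$ be the set of $a\in\P^1(K)$ whose fiber $F^{-1}(a)$ is not a single Galois orbit of size $\deg F$. If $a\neq\infty,F(\infty)$, this means that the numerator of $F(x)-a$ is reducible. By the Faltings theorem, $\Red_K(F)$ agrees, up to a finite set, with the union of the images of the $K$-points of finitely many curves of genus at most one. For iterates we obtain a chain
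\begin{equation}\label{chain}
\Red_K(A)\subseteq \Red_K(A^{\circ 2})\subseteq \Red_K(A^{\circ 3})\subseteq\cdots .
\end{equation}
A new infinite family may enter this chain after the first step. For instance, if $A=z^2$ and $K=\Q$, the values $a=-4b^4$ enter at the second step. The problem we consider is whether such families can keep appearing. It belongs to the circle of questions about stability of iterates and ``newly reducible'' iterates (see \cite[Section 19]{survey} and \cite{newly}). Its geometric counterpart, concerning curves \eqref{cur}, is an instance of the problem of Davenport, Lewis, and Schinzel on the reducibility of curves with separated variables (\cite{dls}, \cite{fried}).

The strongest earlier results known to us concern polynomials. K\"onig and Neftin \cite{kn} solved both reducibility problems for compositions of indecomposable polynomials of degree at least five that are not linearly related to powers or Chebyshev polynomials. Behajaina, K\"onig, and Neftin \cite{bkn} solved the Davenport--Lewis--Schinzel problem for pairs of polynomials, and applied the solution to fibers of polynomials over integers and to the stability of their iterates. For rational $A$, Pakovich \cite{aol} observed that the number of components of \eqref{cur} is at most $\deg h$, so that it stabilizes at a level depending on $h$. This does not control chain \eqref{chain}, because the degrees of the relevant maps $h$ are not bounded in advance.

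Our first result says that, modulo finite sets, chain \eqref{chain} always stabilizes. Nothing is assumed about the degree, the monodromy group, or the critical orbits of $A$.

\begin{theorem}\label{t1}
For every rational function $A$ of degree at least two there exists $N=N(A)$ such that the set
$$\Red_K(A^{\circ n})\setminus \Red_K(A^{\circ N})$$
is finite for every $n\geq N$ and every finitely generated field $K\subset\C$ containing the coefficients of $A$.
\end{theorem}

For non-special $A$ we can control the whole factorization of \eqref{fib}. The value $a=A^{\circ k}(b)$ with $b\in K$ generally gives at least $k+1$ factors. Up to finitely many exceptions, such rational preimages account for every splitting at a high level.

\begin{theorem}\label{t2}
For every non-special rational function $A$ of degree $d\geq2$ there exists $N=N(A)$ with the following property. If $K$ is as above and $n>N$, then only finitely many $\alpha\in\P^1(\overline K)$ satisfy
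\begin{equation}\label{alpha}
A^{\circ n}(\alpha)\in\P^1(K),\quad A^{\circ (n-1)}(\alpha)\notin\P^1(K),\quad [K(\alpha):K(A(\alpha))]<d.
\end{equation}
In particular, for all but finitely many $a\in K\setminus A(\P^1(K))$, the numerators of $A^{\circ n}(x)-a$ and $A^{\circ N}(x)-a$ have equally many irreducible factors, and hence at most $d^N$ of them.
\end{theorem}

For curves \eqref{cur} there are no exceptions, and the level of stabilization depends on $h$ only through the genus of its source.

\begin{theorem}\label{t3}
For every rational function $A$ of degree at least two and every $g\geq0$ there exists $N=N(A,g)$ such that the following holds for each compact Riemann surface $R$ of genus at most $g$ and each non-constant holomorphic map $h:R\to\P^1(\C)$.
\begin{enumerate}
\item[1.] If curve \eqref{cur} is irreducible for $n=N$, then it is irreducible for all $n$.
\item[2.] If $A$ is non-special and $h$ is not of the form $A\circ h'$, then curves \eqref{cur} with $n\geq N$ all have the same number of irreducible components.
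\end{enumerate}
In particular, there are rational functions $h_1,\dots,h_s$ such that, for $n\geq N(A,0)$ and rational $h$, curve \eqref{cur} is reducible if and only if $h=h_i\circ h'$ for some $i$ and some rational function $h'$.
\end{theorem}

Special functions have to be excluded from the second statement. Indeed, $-T_{2^k}$ is not of the form $T_2\circ h'$, while the curve $T_{2^k}(x)+T_{2^k}(y)=0$ has $2^{k-1}$ components. Let us also say what is not proved. We give no explicit value of $N$. The finite sets in Theorems \ref{t1} and \ref{t2} depend on $n$, so these theorems do not settle the conjecture of Jones and Levy \cite{jl} on eventual stability for an individual $a$ in a number field.

The starting point of the proof is the method by which Pakovich \cite{inv} described invariant curves of endomorphisms of $\P^1\times\P^1$. It has two parts. First, a map whose fiber products with maps of growing degree stay irreducible and of low genus has an orbifold of non-negative Euler characteristic. Second, a covering that reproduces itself under pullback by $A$ makes $A$ a ``generalized Latt\`es map'', and this obstruction disappears after one semiconjugacy. We apply both parts to subgroups of the Galois group of the tree of preimages of a generic point. Combined with Levin's theorem on symmetries of Julia sets \cite{lev}, they show that one branch of the tree can be shuffled almost freely while all the others stay fixed. It follows that an inertia element rarely preserves a new factor of $A^{\circ n}(x)-t$, and so the curves parametrizing such factors have large genus.

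Several other ideas are borrowed. Estimating a genus through proportions of fixed points goes back to Guralnick and Thompson \cite{gt}, and combining genus growth with the Faltings theorem follows the pattern of \cite{ct}. Levin's theorem was applied to curves in $\P^1\times\P^1$ in \cite{gny}. Locally normal subgroups come from \cite{crw}, and the use of rigid stabilizers in Section \ref{s4} is modeled on arguments about invariant random subgroups, such as those in \cite{zheng}. Inertia at a wandering critical orbit is a standard tool (see e.g. \cite{jkmt}). Lemma \ref{sect} is close to a classification due to Adams (see the introduction of \cite{fr}), and to the mixing properties studied in \cite{fr} and \cite{radi}, where commutators play a role similar to the one they play here.

In Section \ref{s2} we collect facts about orbifolds and fiber products. Section \ref{s3} deals with the tree of preimages, and Section \ref{s4} contains the genus estimate. In Section \ref{s5} we treat special functions and prove the three theorems.

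\section{Orbifolds and fiber products}\label{s2}

\subsection{Orbifolds and generalized Latt\`es maps}
Our notation follows \cite[Section 2]{inv}. An \emph{orbifold} $\OO=(R,\nu)$ is a compact Riemann surface $R$ with a function $\nu:R\to\mathbb N$ equal to one outside a finite set of \emph{singular points}. Its Euler characteristic is
$$\chi(\OO)=\chi(R)-\sum_{z\in R}\Big(1-\frac1{\nu(z)}\Big).$$
If $\chi(\OO)<0$, then $\chi(\OO)\leq-1/42$. If $\chi(\OO)\geq0$, then $\OO$ has at most four singular points. For a non-constant holomorphic map $V:R'\to R$, the orbifold $V^*\OO=(R',\nu')$ is defined by
$$\nu'(z)=\frac{\nu(V(z))}{\gcd(\deg_zV,\nu(V(z)))}.$$
Pullback is compatible with composition, and the Riemann--Hurwitz formula gives
\begin{equation}\label{chi}
\chi(V^*\OO)\leq\chi(\OO)\deg V.
\end{equation}

For a non-constant map $U:R\to\P^1(\C)$, let $\OO_2^U$ be the orbifold on $\P^1(\C)$ whose value at $p$ is the least common multiple of the local degrees of $U$ over $p$. Set $\OO_1^U=U^*\OO_2^U$. Then $\chi(\OO_1^U)=\chi(\OO_2^U)\deg U$. Orbifolds of the form $\OO_2^U$ are \emph{good}, that is, they have a universal covering.

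A rational function $A$ of degree at least two is a \emph{generalized Latt\`es map} if $A^*\OO=\OO$ for a good orbifold $\OO$ on $\P^1(\C)$ with at least one singular point. All special functions are of this kind. We need the following results (see \cite{inv}, Section 2.3, in particular Theorem 2.8, and Theorems 4.14 and 4.15).

\begin{theorem}[Pakovich]\label{pak}
Let $A$ be a rational function of degree at least two.
\begin{enumerate}
\item[1.] If an iterate of $A$ is a generalized Latt\`es map, then so is $A$.
\item[2.] If $A$ is non-special, then there exist rational functions $\theta$ and $B$ such that $A\circ\theta=\theta\circ B$, $\C(\theta,B)=\C(z)$, and $B$ is not a generalized Latt\`es map.\qed
\end{enumerate}
\end{theorem}

\subsection{Fiber products of low genus}
Let $U$ and $V$ be non-constant maps from compact Riemann surfaces to $\P^1(\C)$, and suppose that $U(z_1)=V(z_2)$. By Abhyankar's lemma, at each point of the normalized fiber product above $(z_1,z_2)$, the projection to the source of $V$ has local degree
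\begin{equation}\label{abh}
\frac{\deg_{z_1}U}{\gcd(\deg_{z_1}U,\deg_{z_2}V)}.
\end{equation}
The next lemma is a form of Pakovich's genus bound (\cite{genus}; see \cite[Theorem 6.4]{inv}). We include the proof since we allow the source of $V$ to have positive genus.

\begin{lemma}\label{gen}
Let $U$ be a rational function and $V:R\to\P^1(\C)$ a non-constant holomorphic map. Assume that their fiber product is irreducible and has genus at most one. If $\deg V>84\deg U$, then $\chi(\OO_2^U)\geq0$.
\end{lemma}

\begin{proof}
Let $W$ be the normalized fiber product. Both $W$ and $R$ have genus at most one, so the projection $W\to R$, which has degree $\deg U$, has at most $2\deg U$ critical values. By \eqref{abh}, every singular point of $V^*\OO_2^U$ is among them. Hence $\chi(V^*\OO_2^U)\geq-2\deg U$. If $\chi(\OO_2^U)<0$, then \eqref{chi} gives $\chi(V^*\OO_2^U)\leq-\deg V/42$, and therefore $\deg V\leq84\deg U$.
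\end{proof}

\begin{lemma}\label{four}
If $U$ is a rational function with $\chi(\OO_2^U)\geq0$, then on the normalization of each component of the curve $U(x)=U(y)$ the function $x$ has at most four critical values.
\end{lemma}

\begin{proof}
By \eqref{abh}, these critical values are singular points of $\OO_1^U$, and $\chi(\OO_1^U)\geq0$.
\end{proof}

\subsection{The curves $A^{\circ k}(x)=A^{\circ k}(y)$}
Let $J$ be the Julia set of $A$ and $\mu$ its measure of maximal entropy. The support of $\mu$ is the infinite set $J$, and $A^*\mu=d\,\mu$. Since $\mu$ has continuous local potentials, the pullback $y^*\mu$ depends continuously on the holomorphic map $y$ for locally uniform convergence. It vanishes when $y$ is constant. We use the following case of \cite[Theorem 1]{lev} (see also \cite[Section 2.4]{gny}).

\begin{theorem}[Levin]\label{levin}
Let $A$ be non-special and let $D$ be a disc centered at a point of $J$. Let $\mathcal H$ be a family of holomorphic maps $y:D\to\P^1(\C)$ with $y^{-1}(J)=J\cap D$ and $y^*\mu=\mu|_D$. If $\mathcal H$ is normal and has no constant limit functions, then it is finite.\qed
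\end{theorem}

\begin{proposition}\label{fin}
Let $A$ be non-special and $s\geq0$. Among the irreducible components of the curves $A^{\circ k}(x)=A^{\circ k}(y)$, $k\geq1$, there are only finitely many on whose normalization the function $x$ has at most $s$ critical values.
\end{proposition}

\begin{proof}
Suppose there are infinitely many. Take $s+1$ disjoint discs centered at points of $J$. One of them, $D$, is free of critical values for infinitely many of these components. Each such component contains the graph of a holomorphic map $y_i:D\to\P^1(\C)$, and the maps $y_i$ are distinct. Since $A^{\circ k_i}\circ y_i=A^{\circ k_i}$ for some $k_i$, we have $y_i^{-1}(J)=J\cap D$ and $y_i^*\mu=\mu|_D$. As $\mu(D)>0$, no subsequence converges to a constant.

If the family $\{y_i\}$ were not normal, Zalcman's lemma \cite{zal} would give $z_i\to z_0\in D$ and $\rho_i\to0$ such that, along a subsequence, $y_i(z_i+\rho_iw)$ converges to a non-constant meromorphic function $Y$ on $\C$. Then $Y^*\mu$ is the limit of the pullbacks of $\mu$ by the maps $z_i+\rho_iw$, which tend to a constant. So $Y^*\mu=0$. This is impossible, because $Y$ omits at most two values and $J$ is infinite. Thus the family is normal, in contradiction with Theorem \ref{levin}.
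\end{proof}

\section{The tree of preimages}\label{s3}

\subsection{Notation and formulation of the result}\label{not}
In Sections \ref{s3} and \ref{s4}, the function $A$ is non-special. We denote by $P$ its postcritical set, that is, the set of critical values of all its iterates.

Let $t$ be transcendental over $\C$, and let $\T_n$ be the set of solutions of $A^{\circ n}(x)=t$ in an algebraic closure of $\C(t)$. Joining $x$ to $A(x)$ turns the union of the \emph{levels} $\T_n$, $n\geq0$, into a tree $\T$. A \emph{sibling set} is a set $A^{-1}(x)$ with $x\in\T$. An \emph{end} is a sequence $\xi=(x_n)$ with $x_0=t$ and $A(x_{n+1})=x_n$. The ends form a compact space $\partial\T$, which we provide with the uniform probability measure. For a vertex $x$, we write $\T(x)$ for the subtree consisting of $x$ and its iterated preimages, and $\partial\T(x)$ for the set of ends passing through $x$.

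Let $\Omega$ and $\Omega_x$ be the fields generated over $\C$ by $\T$ and $\T(x)$, and set
$$G=\Gal(\Omega/\C(t)),\qquad G_x=\Gal(\Omega_x/\C(x)).$$
Stabilizers in a subgroup $M\subseteq G$ are denoted by $\St_M$, and $\St=\St_G$. The group $G$ is transitive on each level and on $\partial\T$. The restriction map $\St(x)\to G_x$ is onto, and the action of $G_x$ on $\T(x)$ is isomorphic to that of $G$ on $\T$. For an end $\xi=(x_n)$, put $L_\xi=\bigcup_n\C(x_n)$. By the L\"uroth theorem, every finite extension of $\C(t)$ inside $L_\xi$ is a rational function field.

Fix a place of $\Omega$ above a point $p\in\P^1(\C)$ and a topological generator $\gamma$ of its inertia group. Each $x\in\T_n$ has a \emph{value} at this place, which is a point $z$ with $A^{\circ n}(z)=p$. The vertices of $\T_n$ with value $z$ form one $\gamma$-cycle, of length $e=\deg_zA^{\circ n}$. For such a vertex $x$, the element $\gamma^e$ restricts to a generator of an inertia group of $\Omega_x/\C(x)$ above $z$. This restriction is trivial if and only if $z\notin P$.

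The \emph{rigid stabilizer} $\Rist(x)$ is the closed subgroup of $G$ consisting of the elements that fix all ends outside $\partial\T(x)$. It is a normal subgroup of $\St(x)$. The aim of this section is the following statement.

\begin{theorem}\label{rist}
For every vertex $x$, all orbits of $\Rist(x)$ on $\partial\T(x)$ are open. In particular, there are finitely many of them.
\end{theorem}

Proposition \ref{fin} will be used through the next lemma.

\begin{lemma}\label{div}
If $(x_n)$ and $(y_n)$ are distinct ends, then the number of branch points of the extension $\C(x_n,y_n)/\C(x_n)$ tends to infinity with $n$.
\end{lemma}

\begin{proof}
Let $n_0$ be the first index with $x_{n_0}\neq y_{n_0}$. For $n\geq n_0$, the irreducible curve with generic point $(x_n,y_n)$ lies in the curve $A^{\circ k}(x)=A^{\circ k}(y)$ exactly when $k>n-n_0$. These curves are therefore distinct, and Proposition \ref{fin} applies.
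\end{proof}

\subsection{Normal subgroups}
Let $M$ be a closed normal subgroup of $G$ and $\xi=(x_n)$ an end. The fixed fields $E_n$ of the groups $M\St(x_n)$ form an increasing tower. We have $E_n\subseteq\C(x_n)$, and $[E_n:\C(t)]$ is the number of orbits of $M$ on $\T_n$. If these degrees are bounded, then $M$ has finitely many orbits on $\partial\T$. These orbits are closed, and so they are also open.

\begin{proposition}\label{norm}
All orbits of a non-trivial closed normal subgroup $M$ of $G$ on $\partial\T$ are open.
\end{proposition}

\begin{proof}
Choose an end $\xi=(x_n)$ and $m\in M$ with $m\xi\neq\xi$, and assume that $[E_n:\C(t)]\to\infty$. Fix $n$ and write $E_n=\C(U(x_n))$ with $U$ rational. For every $n'\geq n$, the set of conjugates of $x_n$ over $E_{n'}$ is the orbit $Mx_n$. Hence $\C(x_n)$ and $E_{n'}$ are linearly disjoint over $E_n$. Their compositum lies in $\C(x_{n'})$ and so has genus zero. Taking $n'$ large, we get $\chi(\OO_2^U)\geq0$ from Lemma \ref{gen}.

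Since $U(mx_n)=U(x_n)$, Lemma \ref{four} shows that $\C(x_n,mx_n)/\C(x_n)$ has at most four branch points. This holds for all $n$, which contradicts Lemma \ref{div}.
\end{proof}

\subsection{The case where $P$ is infinite}\label{inf}
Let $c$ be a critical point with infinite orbit. Choose $p=A^{\circ m}(c)$, $m\geq1$, so far along this orbit that every critical point $c'$ whose orbit meets it satisfies $A^{\circ i}(c')=p$ for some $i=i(c')\geq1$.

Fix $k\geq1$ and put $q=A^{\circ k}(p)$. If $c'$ is critical and $A^{\circ j}(c')=q$, then $j=i(c')+k$, since the orbit of $c'$ is infinite. Consequently $A^{\circ k}$ is unramified over $q$, and $p$ is the only point of $P$ that $A^{\circ k}$ maps to $q$. An inertia generator above $q$ therefore fixes $\T_k$ pointwise and acts trivially on all subtrees $\T(x)$, $x\in\T_k$, except one. On the remaining subtree it acts as an inertia generator above $p$. Since $G$ is transitive on $\T_k$, it follows that for each $x\in\T_k$ the image of $\Rist(x)$ in $G_x$ is a normal subgroup containing the inertia groups above $p$.

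Theorem \ref{rist} thus follows in this case from Proposition \ref{norm}, applied to $G_x$: the image is non-trivial because $p\in P$.

\subsection{The case where $P$ is finite and $A$ is not a generalized Latt\`es map}\label{pcf}
Both conditions in the title are assumed throughout this subsection.

\begin{lemma}\label{sect}
Let $V$ be an open normal subgroup of $G$ and $(x_n)$ an end. Then the restriction map $\St_V(x_n)\to G_{x_n}$ is onto for all large $n$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the fixed field of $V$, and set $\Lambda_n=\Lambda(x_n)\cap\Omega_{x_n}$. This is a finite Galois extension of $\C(x_n)$, and we have to show that its degree is one for large $n$. Since $\Lambda(x_n)$ and $\Omega_{x_n}$ are linearly disjoint over $\Lambda_n$,
$$\Lambda_{n+1}\subseteq\Lambda(x_{n+1})\cap\Omega_{x_n}=\Lambda_n(x_{n+1}).$$
So the degrees $[\Lambda_n:\C(x_n)]$ do not increase. For large $n$ they are equal to a constant $\lambda$, and then $\Lambda_{n+1}=\Lambda_n(x_{n+1})$.

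Let $\OO_n$ be the orbifold given by the ramification indices of $\Lambda_n/\C(x_n)$. By \eqref{abh}, $\OO_{n+1}=A^*\OO_n$ for large $n$. The singular points of $\OO_n$ lie in the finite set $P$, and its indices divide $\lambda$. Hence $\OO_{n+r}=\OO_n$ for some large $n$ and some $r\geq1$. If $\lambda>1$, then $\OO_n$ has singular points, and $A^{\circ r}$ is a generalized Latt\`es map. This is excluded by Theorem \ref{pak}.
\end{proof}

A closed subgroup of $G$ is \emph{locally normal} if its normalizer is open. The intersection of two locally normal subgroups is locally normal.

\begin{proposition}\label{loc}
If a locally normal subgroup $M$ moves an end $\xi=(x_n)$, then the orbit $M\xi$ is open.
\end{proposition}

\begin{proof}
Suppose first that $M\xi$ is infinite. Let $V$ be an open normal subgroup of $G$ normalizing $M$. For large $n$, the image of $\St_M(x_n)$ in $G_{x_n}$ is normal by Lemma \ref{sect}. It is non-trivial, because $\St_M(x_n)$ has finite index in $M$ and so moves $\xi$. By Proposition \ref{norm} its orbits are open, and hence $M\xi$ is open.

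It remains to show that $M\xi$ cannot be finite. Suppose it is, and take $\eta=(y_n)\in M\xi$ with $\eta\neq\xi$. The elements of $\St(\xi)$ that normalize $M$ permute the finite set $M\xi$. So an open subgroup of $\St(\xi)$ fixes $\eta$, and the same is true with $\xi$ and $\eta$ interchanged. Therefore $\St_V(\xi)=\St_V(\eta)$ for some open normal subgroup $V$ of $G$. If $\Lambda$ is the fixed field of $V$ and $\lambda=[\Lambda:\C(t)]$, this means that
$$\Lambda L_\xi=\Lambda L_\eta.$$

Let $n$ be large and put $F=\Lambda(x_n,y_n)$. By Lemma \ref{sect}, the fields $\Lambda(x_n)$ and $\Omega_{x_n}$ are linearly disjoint over $\C(x_n)$. Since $\Lambda(x_n)\subseteq F\subseteq\Lambda L_\xi$, the Galois correspondence gives $F=\Lambda(u)$ with $\C(x_n)\subseteq\C(u)\subset L_\xi$. In the same way, $F=\Lambda(v)$ with $\C(y_n)\subseteq\C(v)\subset L_\eta$.

The field $\C(u,v)\subseteq F$ has degree at most $\lambda$ over both $\C(u)$ and $\C(v)$. Its genus is thus at most $(\lambda-1)^2$, and it has at most $2\lambda^2$ branch points over $\C(u)$. The extension $\C(u)/\C(x_n)$ lies in $\Omega_{x_n}$ and is unramified outside $P$. Since $y_n\in\C(u,v)$, the extension $\C(x_n,y_n)/\C(x_n)$ has at most $|P|+2\lambda^2$ branch points. This contradicts Lemma \ref{div}.
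\end{proof}

\begin{lemma}\label{reg}
No closed normal subgroup of $G$ acts simply transitively on $\partial\T$.
\end{lemma}

\begin{proof}
Let $M$ be such a subgroup. If $g\in G$, $g\neq1$, fixes an end $\zeta$, then its set of fixed ends is $\Fix(g)=C\zeta$, where $C$ is the centralizer of $g$ in $M$. Here $C$ is a proper closed subgroup of $M$, and the measure of $\Fix(g)$ is $1/[M:C]$. Thus $G$ has the following property:
\begin{equation}\label{prop}
\parbox{0.8\textwidth}{if $g\neq1$ and $\Fix(g)$ has positive measure, then $\Fix(g)$ is open and has measure at most $1/2$.}
\end{equation}
We shall find an inertia element violating \eqref{prop}.

By Lemma \ref{div} and \eqref{abh}, there exist $n\geq1$ and points $z\notin P$ and $z'$ with $A^{\circ n}(z)=A^{\circ n}(z')=p$ such that $e'=\deg_{z'}A^{\circ n}$ does not divide $e=\deg_zA^{\circ n}$. Increasing $n$ multiplies $e$ and $e'$ by the same factor. Since $p\in P$ and $P$ is finite, we may therefore assume that $p$ is periodic, say of period $r$. Let $\gamma$ be any inertia generator above $p$. Then $\gamma^e\neq1$, and $\gamma^e$ acts trivially on $\T(x)$ for each $x\in\T_n$ with value $z$. Put $b=\deg_pA^{\circ r}$.

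Suppose that $b=1$. Then $\gamma$ fixes an end $(x_k)$ whose values run backwards through the cycle of $p$. On each subtree $\T(x_{rk})$ it acts as an inertia generator above $p$, so $\gamma^e$ is non-trivial on each of these subtrees. Hence $\Fix(\gamma^e)$ has positive measure and is not open.

Suppose that $b>1$. Then $\gamma$ has cycles of length $b^k$ for all $k$, and so it has infinite order. Moreover $b<d^r$, since otherwise all iterated preimages of $p$ would lie in its cycle, which is contained in $P$. If all values of an end lie in the finite set $P$, then they run backwards through the cycle of $p$. The set of such ends has measure $\lim_k(b/d^r)^k=0$. Every other end has a vertex with value outside $P$, and so it is fixed by $\gamma^{j!}$ for all large $j$. Hence the measure of $\Fix(\gamma^{j!})$ tends to one, although $\gamma^{j!}\neq1$. In both cases \eqref{prop} fails.
\end{proof}

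\begin{lemma}\label{inter}
If locally normal subgroups $M$ and $M'$ both move an end $\xi=(x_n)$, then so does $M\cap M'$.
\end{lemma}

\begin{proof}
Let $V$ be an open normal subgroup of $G$ normalizing $M$ and $M'$. The orbits $M\xi$ and $M'\xi$ are open by Proposition \ref{loc}, and they remain open if we replace the two groups by their intersections with $V$. So we may assume that $M$ and $M'$ are normal in $V$.

Suppose that $M\cap M'$ fixes $\xi$. Being normal in $V$, it fixes $V\xi$ pointwise. Take $n$ so large that $\partial\T(x_n)\subseteq M\xi\cap M'\xi$ and that $\St_V(x_n)$ maps onto $G_{x_n}$. The images of $\St_M(x_n)$ and $\St_{M'}(x_n)$ in $G_{x_n}$ are closed, normal, and transitive on $\partial\T(x_n)$. They commute, because $[M,M']\subseteq M\cap M'$. Two commuting transitive permutation groups are simply transitive, which contradicts Lemma \ref{reg}.
\end{proof}

We can now prove Theorem \ref{rist} in the present case. Fix $\eta=(y_n)\in\partial\T(x)$, and let $\xi=(x_n)$ be an end outside $\partial\T(x)$. The group $M_n=\Gal(\Omega/\Omega_{x_n})$ is the pointwise stabilizer of $\T(x_n)$. It is normal in $\St(x_n)$, and hence locally normal. If $M_n$ fixes $\eta$, then $y_n\in\Omega_{x_n}$, and the branch points of $\C(x_n,y_n)/\C(x_n)$ lie in $P$. By Lemma \ref{div}, this cannot happen for large $n$.

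Thus every end outside $\partial\T(x)$ has a neighborhood that is fixed pointwise by a locally normal subgroup moving $\eta$. Finitely many of these neighborhoods cover the complement of $\partial\T(x)$. The intersection of the corresponding subgroups lies in $\Rist(x)$. It moves $\eta$ by Lemma \ref{inter}, and its orbit through $\eta$ is open by Proposition \ref{loc}. So the orbit $\Rist(x)\eta$ is open.

\subsection{Proof of Theorem \ref{rist} for arbitrary non-special $A$}
Take $\theta$ and $B$ as in Theorem \ref{pak}, and choose $w$ with $\theta(w)=t$. The function $\theta$ maps the tree of preimages of $w$ under $B$ to $\T$. Since $\C(\theta,B)=\C(z)$, it is injective on sibling sets, and since $\deg B=\deg A$, it is an isomorphism of trees. This isomorphism commutes with the absolute Galois group of $\C(w)$. Hence the group attached to $B$ is a subgroup of $G$, and its rigid stabilizers are contained in those of $G$. The theorem holds for $B$ by Sections \ref{inf} and \ref{pcf}, and so it holds for $A$.\qed

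\section{The genus of curves of factors}\label{s4}

\subsection{Formulation of the result}
A finite transitive $G$-set $Y$ corresponds to a finite extension of $\C(t)$, namely the fixed field of the stabilizer of a point. We denote its genus by $g(Y)$. For $p\in\P^1(\C)$ choose an inertia generator $\gamma_p$, and let $c_p(Y)$ be the number of cycles of $\gamma_p$ on $Y$ divided by $|Y|$. Equivalently, $c_p(Y)$ is the mean over $y\in Y$ of the reciprocal of the length of the cycle through $y$. The Riemann--Hurwitz formula reads
\begin{equation}\label{rh}
2g(Y)-2=|Y|\Big(-2+\sum_p\big(1-c_p(Y)\big)\Big),
\end{equation}
and all terms of the sum are non-negative.

Call a set $S\subset\T_n$ \emph{admissible} if it contains no sibling set and $A^{\circ(n-1)}(S)$ has at least two elements. The curve attached to the $G$-orbit $GS$ of such a set parametrizes a factor of $A^{\circ n}(x)-t$ that first appears at level $n$ and does not lie above a single root of $A(x)-t$.

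\begin{theorem}\label{main}
For every $g\geq0$ there exists $N$ such that $g(GS)>g$ for all $n>N$ and all admissible sets $S\subset\T_n$.
\end{theorem}

\subsection{Two lemmas}

\begin{lemma}\label{orb}
Let $x$ be a vertex and $m\geq1$. For all large $n$, every non-empty set $S\subseteq\T_n\cap\T(x)$ that contains no sibling set has at least $m$ translates under $\Rist(x)$.
\end{lemma}

\begin{proof}
By Theorem \ref{rist}, there is a level $k$ such that all orbits of $\Rist(x)$ on $\T_k\cap\T(x)$ have at least $m^2$ elements. By the same theorem, if $n$ is large, then for every $u\in\T_k$ the orbits of $\Rist(u)$ on $\T_n\cap\T(u)$ are unions of sibling sets. Let $S'=A^{\circ(n-k)}(S)\subseteq\T_k$.

If $|S'|<m$, then $S'$ has at least $m$ translates, because its translates cover an orbit with at least $m^2$ elements. The same is then true of $S$. Suppose that $|S'|\geq m$. For $u\in S'$, the set $S\cap\T(u)$ is non-empty and contains no sibling set, so it is not invariant under $\Rist(u)$. The groups $\Rist(u)$, $u\in S'$, lie in $\Rist(x)$ and act on disjoint subtrees. They therefore produce at least $2^m$ translates of $S$.
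\end{proof}

\begin{lemma}\label{pair}
There exists $l\geq1$ such that the field $\C(x,y)$ has genus at least two whenever $x,y\in\T_l$ and $A^{\circ(l-1)}(x)\neq A^{\circ(l-1)}(y)$.
\end{lemma}

\begin{proof}
The genus does not increase on passing to a subfield. So if the lemma is false, K\"onig's lemma gives ends $\xi=(x_n)$ and $(y_n)$ with $x_1\neq y_1$ such that all the fields $\C(x_n,y_n)$ have genus at most one.

By Theorem \ref{rist}, there is $k\geq1$ with $\partial\T(x_k)\subseteq\Rist(x_1)\xi$. The stabilizer of $x_k$ in $\Rist(x_1)$ fixes every $y_n$ and is transitive on $\partial\T(x_k)$. Hence, for all $j$ and $n$, the fields $\C(x_{k+j})$ and $\C(x_k,y_n)$ are linearly disjoint over $\C(x_k)$. Their compositum has genus at most one, and $[\C(x_k,y_n):\C(x_k)]\geq d^{n-k}$. Letting $n$ grow and applying Lemma \ref{gen}, we obtain $\chi(\OO_2^{A^{\circ j}})\geq0$ for every $j$. By Lemma \ref{four}, each extension $\C(x_j,y_j)/\C(x_j)$ then has at most four branch points, which contradicts Lemma \ref{div}.
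\end{proof}

\subsection{Proof of Theorem \ref{main}}
Take $l$ from Lemma \ref{pair}, and let $\Sigma$ be the set of critical values of $A^{\circ l}$. Put $\varepsilon=d^{-2l}/|\Sigma|$, and choose integers
$$r\geq2/\varepsilon,\qquad m\geq4r/\varepsilon,\qquad m\geq2g\,d^{2l}.$$
Choose $N\geq l$ so that the conclusion of Lemma \ref{orb} holds for this $m$, all vertices of $\T_l$, and all $n>N$.

Let $S\subset\T_n$ be admissible, with $n>N$, and put $Y=GS$. Pick $x,y\in A^{\circ(n-l)}(S)\subseteq\T_l$ lying above different vertices of $\T_1$, and let $Z$ be the $G$-orbit of the pair $(x,y)$. We have $g(Z)\geq2$ and $|Z|\leq d^{2l}$, and the covering attached to $Z$ is unramified outside $\Sigma$. So \eqref{rh} gives
\begin{equation}\label{Z}
\sum_{p\in\Sigma}\big(1-c_p(Z)\big)\geq2+2d^{-2l}.
\end{equation}

We compare $Y$ with $Z$. Let $a\in G$ be random with respect to the Haar measure. We claim that for every $\gamma\in G$
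\begin{equation}\label{pr}
\operatorname{Prob}\big(\gamma aS=aS,\ \gamma ax\neq ax\big)\leq1/m.
\end{equation}
Indeed, the distribution of $a$ does not change if we replace $a$ by $a\rho$, where $\rho$ is an independent Haar-random element of $\Rist(x)$. Fix $a$, put $\delta=a^{-1}\gamma a$, and note that $\rho x=x$. The event in \eqref{pr} says that $\delta x\neq x$ and $\delta\rho S=\rho S$. Since $\rho$ acts trivially on $\T(\delta x)$, it implies
$$\rho\big(S\cap\T(x)\big)=\delta^{-1}\big(S\cap\T(\delta x)\big).$$
The right side does not depend on $\rho$. The left side is uniformly distributed over at least $m$ sets, by Lemma \ref{orb}. This proves \eqref{pr}, and the same estimate holds for $y$.

Fix $p\in\Sigma$ and apply these estimates to $\gamma=\gamma_p^j$, $1\leq j\leq r$. Outside an event of probability at most $2r/m$, the length of the $\gamma_p$-cycle through $aS$ either exceeds $r$ or is a multiple of the length of the cycle through $(ax,ay)$. Averaging the reciprocals of the lengths, we get
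$$c_p(Y)\leq c_p(Z)+\frac1r+\frac{2r}m\leq c_p(Z)+\varepsilon.$$
Together with \eqref{Z}, this gives $\sum_{p\in\Sigma}(1-c_p(Y))\geq2+d^{-2l}$. Lemma \ref{orb} also shows that $|Y|\geq m$. Hence, by \eqref{rh},
$$2g(Y)-2\geq m\,d^{-2l}\geq2g.\eqno{\Box}$$

\section{Reducible fibers}\label{s5}

\subsection{The case of special functions}
For special $A$ the genus does not grow, and a different argument is needed. For $A=z^d$, the following statement is contained in Capelli's criterion.

\begin{proposition}\label{spec}
Let $A$ be special, and let $K_0$ be the field generated by its coefficients. There exist $N$ and a finite set $E\subset\P^1(\overline{K_0})$ with the following property. For every field $K\supseteq K_0$ and every $a\in\P^1(K)\setminus E$, each fiber $(A^{\circ n})^{-1}(a)$ has $d^n$ points, and if $\Gal(\overline K/K)$ is transitive on the fiber for $n=N$, then it is transitive for all $n$.
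\end{proposition}

\begin{proof}
We have $A\circ\theta=\theta\circ L$, where $\theta$ is the quotient of an algebraic group $\mathbb G$ by a finite group $\Gamma$ of automorphisms, and $L$ is a self-map of $\mathbb G$ that commutes with $\Gamma$. The group $\mathbb G$ is $\mathbb G_m$ or an elliptic curve, and $L$ is an isogeny $L_0$ of degree $d$ followed by a translation. For Latt\`es maps this is \cite[Theorem 3.1]{mil}. For the other special functions one takes, after conjugation, $\theta=z$ or $\theta=(z+1/z)/2$. These data are defined over a finite extension $K_1$ of $K_0$. In the Latt\`es case this is because $\theta$ is a cyclic covering branched over the postcritical set, and $L$ is one of finitely many lifts of $A$.

Let $E$ consist of the critical values of $\theta$ and the points omitted by $\theta$. For $a\notin E$, choose $w_0$ with $\theta(w_0)=a$. Its stabilizer in $\Gamma$ is trivial, so $\theta$ maps the $d^n$ preimages of $w_0$ under $L^{\circ n}$ bijectively onto $(A^{\circ n})^{-1}(a)$. After one end is chosen, the ends of the tree of preimages of $a$ are identified with the profinite group
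$$W=\varprojlim\ker L_0^{\circ n}.$$
The vertices of level $n$ correspond to the cosets of $W_n=\ker(W\to\ker L_0^{\circ n})$. The group $W$ is topologically generated by two elements. So the subgroups $d^jW$ are open, they have trivial intersection, and $[d^jW:d^{j+1}W]\leq d^2$.

Put $H=\Gal(\overline K/K)$. The elements of $H$ fixing $K_1$ and $w_0$ act on $W$ by affine maps $\tau\mapsto u\tau+c$. Those for which $(u-1)W\subseteq d^2W$ form a closed subgroup $H_1$, whose index in $H$ is at most
$$I=[K_1:K_0]\cdot|\Gamma|\cdot|\Aut(W/d^2W)|.$$
Choose $k$ with $(1-d^{-2})^k<1/I$, and then $N$ with $W_N\subseteq d^kW$. These numbers do not depend on $K$ or $a$.

Assume that $H$ is transitive on level $N$, and let $X$ be the $H_1$-orbit of $0$. Then $X$ meets at least a fraction $1/I$ of the cosets of $W_N$, and hence at least this fraction of the cosets of $d^kW$. Call an index $j$ \emph{full} if $X\cap d^jW$ maps onto $d^jW/d^{j+1}W$. Since $H_1$ is transitive on $X$, the same condition then holds in every coset of $d^jW$ that meets $X$. If $j$ is not full, the fraction of cosets met by $X$ is multiplied by at most $1-d^{-2}$ on passing from $d^jW$ to $d^{j+1}W$. Therefore some $j<k$ is full.

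If $j$ is full, then so is $j+1$. Indeed, if $\sigma\in H_1$ acts by $\tau\mapsto u\tau+c$ with $c\in d^jW$, then
$$\sigma^d(0)=(1+u+\dots+u^{d-1})c\equiv dc\pmod{d^{j+2}W}.$$
As $X$ is closed, it follows that $X\supseteq d^kW\supseteq W_N$. So the $H$-orbit of $0$ contains all ends through one vertex of level $N$. Since $H$ is transitive on this level, it is transitive on the set of all ends.
\end{proof}

\subsection{Proof of Theorems \ref{t1}, \ref{t2}, and \ref{t3}}\mbox{}

\smallskip
\noindent{\it Proof of Theorem \ref{t2}.}
Take $N\geq1$ from Theorem \ref{main} with $g=1$, and let $n>N$. Over the complement of the critical values of $A^{\circ n}$, consider the pairs $(a,S)$ such that $S\subset(A^{\circ n})^{-1}(a)$ contains no full fiber of $A$ and $A^{\circ(n-1)}(S)$ has at least two elements. They form a finite \'etale covering $\mathcal Y$ defined over $K$. Its geometric components correspond to the $G$-orbits of admissible subsets of $\T_n$, so they all have genus at least two. By the Faltings theorem for finitely generated fields \cite{fal}, the set $\mathcal Y(K)$ is finite.

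Let $\alpha$ satisfy \eqref{alpha}, and assume that $a=A^{\circ n}(\alpha)$ is not a critical value of $A^{\circ n}$. Let $S$ be the Galois orbit of $\alpha$ over $K$. By the second condition in \eqref{alpha}, the set $A^{\circ(n-1)}(S)$ has at least two elements. By the third condition, each fiber of $A$ contains fewer than $d$ points of $S$. Thus $(a,S)\in\mathcal Y(K)$, which leaves finitely many possibilities for $a$ and for $\alpha$.

Now let $a\notin A(\P^1(K))$. Then the second condition in \eqref{alpha} holds automatically, at every level, for the preimages of $a$. Apply what has been proved to the levels $N+1,\dots,n$. For all but finitely many such $a$, the $A$-preimage of each Galois orbit in $(A^{\circ j})^{-1}(a)$, $N\leq j<n$, is a single orbit. This gives the last assertion.\qed

\medskip
\noindent{\it Proof of Theorem \ref{t1}.}
For special $A$, apply Proposition \ref{spec}. Let $A$ be non-special, and take $N$ from Theorem \ref{t2}. If $a\notin\Red_K(A^{\circ N})$, then $a\notin A(\P^1(K))$, and $(A^{\circ N})^{-1}(a)$ is a single Galois orbit. By Theorem \ref{t2}, for all but finitely many such $a$ the fiber $(A^{\circ n})^{-1}(a)$ is also a single orbit, and it has $d^n$ points unless $a$ is a critical value of $A^{\circ n}$.\qed

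\medskip
\noindent{\it Proof of Theorem \ref{t3}.}
Embed the function field $\C(R)$ in the algebraic closure of $\C(t)$ by sending $h$ to $t$. The components of \eqref{cur} correspond to the orbits of the absolute Galois group of $\C(R)$ on $\T_n$. If $A$ is special, the first statement follows from Proposition \ref{spec} with $K=\C(R)$ and $a=h$.

Let $A$ be non-special, take $N\geq1$ from Theorem \ref{main}, and let $H$ be the image in $G$ of the absolute Galois group of $\C(R)$. The condition $h\neq A\circ h'$ means that $H$ fixes no vertex of $\T_1$. Suppose that it holds, and that $H$ has more orbits on $\T_n$ than on $\T_{n-1}$ for some $n>N$. Then some orbit $S\subset\T_n$ is not a union of sibling sets. As $H$ is transitive on $S$, this orbit contains no sibling set at all. The set $A^{\circ(n-1)}(S)$ is an $H$-orbit in $\T_1$, so it has at least two elements. Thus $S$ is admissible. But the fixed field of its stabilizer lies in $\C(R)$, so $g(GS)\leq g$, contrary to Theorem \ref{main}. This proves the second statement. It implies the first, because \eqref{cur} is reducible for all $n\geq1$ when $h=A\circ h'$.

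Finally, let $N=N(A,0)$, and let $\Omega_N$ be the splitting field of $A^{\circ N}(x)-t$ over $\C(t)$. There are finitely many rational function fields $\C(u_1),\dots,\C(u_s)$ between $\C(t)$ and $\Omega_N$ over which $A^{\circ N}(x)-t$ is reducible. Write $t=h_i(u_i)$. If $h=h_i\circ h'$, then \eqref{cur} is reducible for all $n\geq N$. Conversely, if $h$ is rational and \eqref{cur} is reducible for some $n$, then it is reducible for $n=N$. In this case $\C(y)\cap\Omega_N$ is one of the fields $\C(u_i)$ by the L\"uroth theorem, and so $h=h_i\circ h'$.\qed

\end{document}
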